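\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath}
\usepackage{hyperref}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\rmi}{\mathrm{i}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Reg}{\mathcal{R}}
\newcommand{\Rt}{\widetilde{\mathcal{R}}}
\newcommand{\Rad}{\mathcal{N}}
\newcommand{\App}{\mathcal{A}}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\med}{median}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{example}[theorem]{Example}
\newtheorem{remark}[theorem]{Remark}

\begin{document}
\title[A METRIC AKBULUT--KING THEOREM]{INNER LIPSCHITZ GEOMETRY OF REAL AND MIXED SINGULARITIES: A METRIC AKBULUT--KING THEOREM}
\author{Claude}
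\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine, in every dimension, which inner Lipschitz geometries occur at isolated singularities of real algebraic sets. A semialgebraic germ with an isolated singularity is inner bi-Lipschitz equivalent to a real algebraic germ with an isolated singularity if and only if its link bounds. If the link bounds a parallelizable manifold, the germ is realised by a polynomial map with a weakly isolated singularity, which is a mixed polynomial map when the dimension is even. We also prove that every closed Nash submanifold of $\R^n$, compact or not, is inner bi-Lipschitz equivalent to a nonsingular real algebraic set.

For the proofs, we obtain a normal form for the inner metric of an arbitrary isolated singularity, given by finitely many transverse hypersurfaces of the link with prescribed widths. We then produce these widths on an algebraic set by folding it with rational functions.
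\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

A mixed polynomial map $f:\C^n\to\C^k$ has components that are polynomials in $z$ and $\bar z$, so it is an arbitrary real polynomial map $\R^{2n}\to\R^{2k}$ written in complex coordinates. Since the work of Oka \cite{Oka}, the topology of the zero sets $V(f)$ has been studied extensively. Their Lipschitz geometry was taken up by Medeiros, Sampaio and Sanchez Quiceno in \cite{MSS}. For non-degenerate mixed polynomials in two variables, they extract outer Lipschitz invariants from the Newton diagram, as a step towards a classification.

A classification also has to say which types occur. In topology, this was settled by Akbulut and King. A closed manifold is the link of an isolated real algebraic singularity if and only if it bounds \cite{AK1}, and it is the link of a weakly isolated singularity of a polynomial map if it bounds a parallelizable manifold \cite{AK2}. Much less is known about the metric. Birbrair \cite{Bir} classified semialgebraic surface germs up to inner bi-Lipschitz equivalence by H\"older complexes, and Birbrair and Sobolevsky \cite{BS} realised these complexes by \emph{semialgebraic} surfaces. Fernandes and Sampaio \cite{FS} made the classification global, and Birbrair, Neumann and Pichon \cite{BNP} treated normal complex surfaces. Jelonek, Menani and Michalska \cite{JMM} constructed normally embedded algebraic models of real algebraic curves. In higher dimensions we have Valette's Lipschitz triangulations \cite{Va1}, but we know of no general algebraic realisation theorem.

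This leads to two questions:
\textit{
\begin{itemize}
\item[$\mathcal{Q}_1$.] Which inner Lipschitz geometries occur at isolated singularities of real algebraic sets, and of mixed polynomial maps?
\item[$\mathcal{Q}_2$.] Does the inner metric of an isolated singularity have a normal form, described by finitely many smooth data on its link?
\end{itemize}}

One might expect metric obstructions in $\mathcal{Q}_1$. The substitution $s\mapsto -s$ in analytic arcs pairs the zones of an algebraic germ with each other, and for the outer metric this pairing is an obstruction even for curves (Example~\ref{ex:outer}). Approximation does not answer the question either: a semialgebraic germ of positive codimension can be approximated to any order by algebraic germs \cite{FFW}, but such approximations need not preserve its topology. Our main result says that for the inner metric the topological obstruction is the only one.

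\begin{theorem}\label{thm:main}
Let $(X,0)$ be a semialgebraic germ of any dimension with an isolated singularity.
\begin{enumerate}
\item[(i)] $X$ is inner bi-Lipschitz equivalent to a real algebraic germ with an isolated singularity if and only if its link bounds.
\item[(ii)] If the link bounds a parallelizable manifold, then $X$ is inner bi-Lipschitz equivalent to $V(f)$ for a real polynomial map $f$ with a weakly isolated singularity. If $\dim X$ is even, $f$ can be taken to be a mixed polynomial map.
\end{enumerate}
\end{theorem}

For instance, every $4$-dimensional germ with an isolated singularity has an algebraic model, which is given by a mixed polynomial map with a weakly isolated singularity if the link is orientable. Theorem~\ref{thm:main} comes from a stronger statement: any one algebraic model of a link can be re-embedded so as to carry any inner geometry with that link.

\begin{theorem}\label{thm:flex}
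Let $(X,0)$ be a semialgebraic germ and $(Y,0)$ a real algebraic germ, both with isolated singularities, whose links are diffeomorphic. Then there is a real algebraic germ $(Y',0)$ with an isolated singularity such that:
\begin{enumerate}
\item[(i)] there is a semialgebraic homeomorphism $(Y,0)\to (Y',0)$ that is a Nash diffeomorphism off the origin;
\item[(ii)] $Y'$ is inner bi-Lipschitz equivalent to $X$.
\end{enumerate}
If $Y$ is defined by a polynomial map with a weakly isolated singularity, then so is $Y'$.
\end{theorem}

Applied at infinity, the construction gives a Lipschitz version of the Nash--Tognoli theorem. Here there is no obstruction at all.

\begin{theorem}\label{thm:infty}
Every Nash submanifold of $\R^n$ that is closed as a subset is inner bi-Lipschitz equivalent to a nonsingular real algebraic set.
\end{theorem}

These results rest on a positive answer to $\mathcal{Q}_2$, which is stated precisely as Theorem~\ref{thm:normal}.

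\begin{theorem}\label{thm:normalintro}
Let $(X,0)$ be a semialgebraic germ with an isolated singularity and link $\Lambda$. For every large $N$, the germ $X\setminus\{0\}$ is inner bi-Lipschitz equivalent to $(0,t_0]\times\Lambda$ with a metric
\[
dt^2+t^{2N}g_\Lambda+\sum_{i=1}^r a_i^2\,du_i^2 .
\]
Here $u_1,\dots,u_r$ are coordinates across collars of mutually transverse smooth hypersurfaces of $\Lambda$, and each width $a_i$ is locally an expression by radicals in $t,u_1,\dots,u_{i-1}$.
\end{theorem}

Thus $X$ is obtained from a very thin horn over $\Lambda$ by inserting bands along hypersurfaces. A resolution of $Y$ supplies an algebraic thin horn. We insert the bands by passing to the graph of rational functions that have tall, thin ridges. The basic example is $\eta^2/((y^2-x)^2+\eta^2)$, with $\eta$ small, which has two ridges over $x>0$ and none over $x<0$. By iterating this doubling, we place ridges in one zone without placing any in the zones paired with it. The inner metric does not distinguish one ridge from a bounded number of parallel ones.

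The paper is organised as follows. Section~\ref{sec:prelim} fixes the terminology and states the published results that we use. Section~\ref{sec:prep} contains two auxiliary results: a uniform version of the semialgebraic Hauptvermutung (Subsection~\ref{sub:haupt}) and a cubical decomposition of semialgebraic germs (Subsection~\ref{sub:towers}). Section~\ref{sec:normal} proves the normal form, and Section~\ref{sec:fold} constructs the rational folds. Theorems~\ref{thm:main}--\ref{thm:infty} are proved in Section~\ref{sec:proofs}. Section~\ref{sec:examples} gives examples and describes the limits of the results.

\section{Preliminaries}\label{sec:prelim}

\subsection{Isolated singularities and their algebraic models}

\begin{definition}
A closed semialgebraic germ $(X,0)\subset\R^n$ has an \textbf{isolated singularity} if $X\setminus\{0\}$ is a smooth submanifold of pure dimension near $0$. For a real algebraic set, we require the points near $0$ to be nonsingular in the algebraic sense. The \textbf{link} is the closed manifold $X\cap\{|x|=r\}$, for small $r>0$. It \textbf{bounds} if it is the boundary of a compact smooth manifold.

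A polynomial map $f:(\R^n,0)\to(\R^k,0)$ has a \textbf{weakly isolated singularity} if it is a submersion at all points of $V(f)\setminus\{0\}$ near $0$, where $V(f)=f^{-1}(0)$.
\end{definition}

If $X$ is compact and $X\setminus\{0\}$ is smooth, we write $X_{\rm ext}=X\cap\{|x|\ge r\}$ for small $r$. Up to diffeomorphism, this manifold with boundary depends only on the Nash manifold $X\setminus\{0\}$; see \cite[VI.2]{Sh1}.

\begin{theorem}\label{thm:AK}
\begin{enumerate}
\item[(i)] \cite{AK1} A closed manifold that bounds is the link of a real algebraic germ with an isolated singularity.
\item[(ii)] \cite{AK2} The boundary of a compact submanifold of a sphere, of positive codimension and with trivial normal bundle, is the link of a weakly isolated singularity of a polynomial map. In particular, so is the boundary of any compact parallelizable manifold.
\item[(iii)] \cite[Chapter~14]{BCR}, \cite[Remark~VI.2.11]{Sh1} Every Nash submanifold of $\R^n$ is Nash diffeomorphic to a nonsingular real algebraic set.
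\end{enumerate}
\end{theorem}

\subsection{Tools from Lipschitz geometry}

We write $f\lesssim g$ if $f\le Cg$ for some constant $C$, and $f\approx g$ if $f\lesssim g\lesssim f$. Inequalities between differential forms are inequalities between seminorms on tangent spaces.

\begin{definition}
A continuous map is \textbf{inner Lipschitz} if it increases lengths of curves by at most a constant factor. A homeomorphism is \textbf{inner bi-Lipschitz} if both it and its inverse are inner Lipschitz. A function is \textbf{given by radicals} if it is built from the coordinates and real constants by sums, products, inverses of nowhere zero functions and positive roots of positive functions.
\end{definition}

We often use the {\L}ojasiewicz inequality in this form: a positive continuous semialgebraic function on a punctured closed germ lies between $|x|^C$ and $|x|^{-C}$ for some $C$. Put
\[
\mathcal{C}_k(R)=\{(t,x)\in\R\times\R^k : t\ge0,\ |x|\le Rt\}.
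\]

\begin{theorem}[Valette]\label{thm:valette}
The following hold for germs at the origin.
\begin{enumerate}
\item[(i)] \cite[Theorem~4.14]{Va2} Let $W\subset\mathcal{C}_k(R)$ be semialgebraic with empty interior. There is a semialgebraic bi-Lipschitz embedding $H:\mathcal{C}_k(R)\to\mathcal{C}_k(R)$, preserving $t$, such that $H(W)$ lies in finitely many graphs of Lipschitz semialgebraic functions of $(t,x_1,\dots,x_{k-1})$.
\item[(ii)] \cite{Va1}, \cite[Chapter~3]{Va3} Let $f\ge0$ be a semialgebraic function on $\R^{k+1}$. There is a finite semialgebraic partition such that, on each piece, $f$ is zero or $\approx$ a product of rational powers of distances to semialgebraic sets.
\end{enumerate}
\end{theorem}

\subsection{Triangulations and smoothings}

\begin{theorem}[Shiota--Yokoi \cite{SY}, {\cite[III.1]{Sh2}}]\label{thm:SY}
A semialgebraic homeomorphism between compact polyhedra is semialgebraically isotopic to a PL homeomorphism.
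\end{theorem}

\begin{theorem}[{\cite[Part~I]{HM}, \cite[Essay~I]{KS}}]\label{thm:CH}
Let $\Sigma$ be a PL manifold. A smoothing of $\Sigma\times\R$ is concordant to one that is a product near $\Sigma\times\{0\}$, relative to any closed subset of $\Sigma\times\{0\}$ near which it is already a product. Moreover, a concordance of smoothings given near a closed subset of a PL manifold extends to the manifold, and concordant smoothings differ by a piecewise differentiable isotopy.
\end{theorem}

We give simplicial complexes the path metric in which every simplex is regular with unit edges. A complex has \textbf{bounded degree} if the number of simplices at a vertex is bounded. Semialgebraic sets or maps have \textbf{bounded complexity} if they are described by a bounded number of polynomials of bounded degree.

\begin{definition}
Let $\ep$ be a positive function on a semialgebraic set with a length metric. A \textbf{uniform triangulation at scale $\ep$} is a triangulation by a complex of bounded degree that multiplies lengths by a factor $\approx\ep$, and whose restrictions to the simplices are semialgebraic of bounded complexity.
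\end{definition}

\begin{lemma}\label{lem:whitney}
Let $X$ be a semialgebraic germ with an isolated singularity, or a compact semialgebraic set that is smooth off $0$. For all large $N$, the set $X\setminus\{0\}$ has a uniform triangulation at scale $|x|^N$.
\end{lemma}

\begin{proof}
By the {\L}ojasiewicz inequality, there is $N_0$ such that $X\cap B(x,|x|^{N_0})$ is a graph over $T_xX$ with second derivatives at most $|x|^{-N_0}$, for small $x$. So if $N>N_0$ and $c$ is small, then $X$ is as flat as we wish at scale $c|x|^N$.

Subdivide barycentrically a decomposition of $\R^n\setminus\{0\}$ into dyadic cubes of side $\approx c|x|^N$. Only finitely many shapes of simplices occur. Now apply Whitney's construction \cite[Chapter~IV]{Wh}, which is quantified in \cite{BKW}. It is local, and its estimates depend only on these shapes and on the flatness of $X$. It yields a linear complex of bounded degree, with simplices of bounded shape and of size $\approx|x|^N$, which the nearest point projection maps onto $X\setminus\{0\}$ homeomorphically and with bounded distortion. This projection is a fixed semialgebraic map, so the complexity is bounded.
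\end{proof}

\section{Some preparatory results}\label{sec:prep}

\subsection{A uniform Hauptvermutung}\label{sub:haupt}

The next result allows us to ignore what a semialgebraic homeomorphism does below the scale of a uniform triangulation. The idea of deriving Lipschitz bounds from finitely many local models goes back to Sullivan \cite{Su} and to Tukia and V\"ais\"al\"a \cite{TV}.

\begin{proposition}\label{prop:haupt}
Let $K,K'$ be complexes of bounded degree and let $h:|K|\to|K'|$ be a homeomorphism. Suppose that, for simplices $\tau\in K$ and $\tau'\in K'$:
\begin{enumerate}
\item[(a)] each of $h(\tau)$ and $h^{-1}(\tau')$ meets a bounded number of simplices;
\item[(b)] the restrictions of $h$ to $\tau\cap h^{-1}(\tau')$ are semialgebraic of bounded complexity.
\end{enumerate}
Then there is a bi-Lipschitz homeomorphism $|K|\to|K'|$ at bounded distance from $h$.
\end{proposition}

\begin{proof}
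Identify $|K|$ with $|K'|$ by $h$, and treat the simplices $\tau$ of $K$ in order of decreasing dimension. Triangulate the closed simplex $\tau$ semialgebraically, compatibly with its faces, with the simplices of $K'$ and with the closures of the cells already chosen. Declare the open simplices that lie in the interior of $\tau$ to be cells. There is a bounded number of rounds. By semialgebraic triviality \cite[Theorem~9.3.2]{BCR}, all these triangulations can therefore be taken of bounded size and complexity.

The closure of each cell is a semialgebraic ball whose boundary is a union of cells. So we have a regular cell complex, in which each simplex of $K$ or $K'$ is a subcomplex with boundedly many cells. Let $J$ be its abstract barycentric subdivision. Coning cell by cell gives a homeomorphism $|J|\to|K|$ that is semialgebraic on each simplex. Hence each simplex $\tau$ of $K$ corresponds to a subcomplex $J_\tau$ that is semialgebraically homeomorphic to $\tau$. By Theorem~\ref{thm:SY}, $J_\tau$ is a PL ball with boundary $J_{\partial\tau}$.

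The complexes $J_\tau$ fall into finitely many isomorphism types. For each type, fix a PL homeomorphism onto a standard simplex. Construct homeomorphisms $|J_\tau|\to\tau$ by induction on $\dim\tau$, extending the boundary map conically in these fixed coordinates. They are uniformly bi-Lipschitz, and together they give a bi-Lipschitz homeomorphism $|J|\to|K|$. The same argument gives one $|J|\to|K'|$. The composite $|K|\to|K'|$ is at bounded distance from $h$, by (a).
\end{proof}

\begin{remark}\label{rem:germs}
If $h$ is defined only between complements of compact sets, discard finitely many simplices. The same proof gives an inner bi-Lipschitz homeomorphism between complements of compact sets. This is the version needed for germs.
\end{remark}

\subsection{Towers}\label{sub:towers}

\begin{definition}
A \textbf{tower} $Z_k\subset\R^{k+1}$ is defined by induction. The tower $Z_0=[0,1)$ has the coordinate $t$ and one cell, $(0,1)$. Given $Z_{k-1}$, take inner Lipschitz functions
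\[
0=\theta_{k,0}\le\dots\le\theta_{k,m}\lesssim t
\]
on it. We require that, on each cell, they are given by radicals and each difference $\theta_{k,j}-\theta_{k,j-1}$ is identically zero or positive. The graphs of these functions over cells, and the nonempty open bands between consecutive graphs, are the cells of level $k$. Then $Z_k$ is a closed subset of $Z_{k-1}\times\R$ consisting of $0$ and some of these cells.
\end{definition}

The following proposition is a variant of Valette's triangulation theorem \cite{Va1}, and its proof follows the same scheme. We need the exact formulas by radicals.

\begin{proposition}\label{prop:tower}
Every closed semialgebraic germ $X\subset\mathcal{C}_k(R)$ is mapped onto the germ of a tower by a semialgebraic inner bi-Lipschitz homeomorphism that preserves $t$.
\end{proposition}

\begin{proof}
Call a tower \emph{monomial} if each cell carries positive inner bi-Lipschitz coordinates $y_0=t,y_1,\dots,y_l$, given by radicals, with two properties. First, $(-\log y_j)_j$ maps the cell onto an open convex cone. Second, for each $s>0$, the maps that raise these coordinates to the power $s$ fit together into a homeomorphism $\psi_s$ of the tower. A \emph{monomial} is a product of rational powers of the $y_j$. A germ $f$ with $0\le f\lesssim t$ is \emph{prepared} if it is inner Lipschitz and, on each cell, zero or $\approx$ a monomial. Let $\hat f$ be the function equal on each cell to zero or to that monomial.

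\smallskip
\noindent\textbf{Claim.} \emph{If $f$ is prepared, then $\hat f$ is inner Lipschitz.}

Since $\hat f\circ\psi_s=\hat f^s$ and $f\approx\hat f$, the functions $(f\circ\psi_s)^{1/s}$ converge locally uniformly to $\hat f$ as $s\to\infty$. So $\hat f$ is continuous, and $f\mapsto\hat f$ commutes with minima.

Suppose that $y_j$ occurs in $\hat f$ on some cell. Fix a point $z$ of the cell and a large constant $D$. For large $s$, the path that starts at $\psi_s(z)$ and multiplies $y_j$ by factors in $[1,D]$ stays in the cell. Its length is $\lesssim y_j(z)^s$, and along it $f$ changes by $\gtrsim\hat f(z)^s$. Hence $\hat f\le y_j$. It follows that $|d\hat f|\lesssim\sum|dy_j|$, which proves the claim.

\smallskip
We now prove the following by induction on $k$. \emph{Given finitely many Lipschitz semialgebraic functions $f_i\ge0$ on $\mathcal{C}=\mathcal{C}_k(R)$ that vanish at $0$, there is a homeomorphism as in the statement from $\mathcal{C}$ onto a monomial tower on which all $f_i$ are prepared.} Taking $f_1=\dist(\cdot,X)$ then gives the proposition. For $k=0$ this is Puiseux's theorem.

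Let $k>0$. Apply Theorem~\ref{thm:valette}(ii), replace the sets that occur by their boundaries, and intersect them with $\mathcal{C}_k(2R)$. We obtain closed semialgebraic germs $W_l\ni0$ with empty interior, one of which is $\partial\mathcal{C}$. On each component of $\mathcal{C}\setminus\bigcup W_l$, each $f_i$ is zero or $\approx$ a product of powers of the $\dist(\cdot,W_l)$. This property is preserved by bi-Lipschitz maps. So by Theorem~\ref{thm:valette}(i), after replacing all sets by their images, we may assume that the $W_l$ lie in the graphs of Lipschitz functions
\[
-2Rt=\theta_0\le\dots\le\theta_m=2Rt\quad\text{on }\mathcal{C}_{k-1}(2R).
\]
Extend the $f_i$ to nonnegative Lipschitz semialgebraic functions on $\R^{k+1}$. Put $w_j=(\theta_j-\theta_{j-1})/2$ and $d_{jl}(z)=\dist((z,\theta_j(z)),W_l)$. Apply the induction hypothesis to these functions on the base:
\begin{itemize}
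\item the $w_j$, the $d_{jl}$, and the minima of all subfamilies of these;
\item the functions $f_i(z,\theta_j(z))$ and $\dist((z,\theta_j(z)),\mathcal{C})$.
\end{itemize}
We get a monomial tower $Z_{k-1}$. Put $\hat\theta_j=2(\hat w_1+\dots+\hat w_j)$. The map that sends each vertical segment $[\theta_{j-1},\theta_j]$ affinely onto $[\hat\theta_{j-1},\hat\theta_j]$ is inner bi-Lipschitz, because $w_j\approx\hat w_j$ and both are inner Lipschitz.

Cut each band into two halves. On the lower half, let $y\in[0,\hat w_j]$ be the height above $\hat\theta_{j-1}$, and cut further along the graphs $y=\min(\hat w_j,\hat d_{j-1,l})$. Treat the upper half symmetrically. Over a cell, the minimum of two of these heights is zero or a monomial, so the heights are totally ordered. Two of them are equal everywhere or nowhere, since the cone is open. With $y$ as the new coordinate on band cells, we obtain a monomial tower, and $\mathcal{C}$ corresponds to a closed union of its cells.

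The $f_i$ are prepared on the graphs of the $\hat\theta_j$. Consider the rest of a lower half-band. The $W_l$ lie in Lipschitz graphs, so $\dist(\cdot,W_l)\gtrsim y$ there. The triangle inequality then gives
\[
\dist(\cdot,W_l)\approx y+\hat d_{j-1,l}.
\]
On each new cell, this is $\approx y$ or $\approx\hat d_{j-1,l}$. The same holds on upper half-bands, so the $f_i$ are prepared.
\end{proof}

Let $Z$ be a tower. Call a pair $\beta=(k,j)$ a \textbf{band} of level $k$, and regard its width $\omega_\beta=\theta_{k,j}-\theta_{k,j-1}$ as a function on $Z$. For a cell $c$, let $I(c)$ be the set of bands used to form $c$. For $\beta\in I(c)$, write the $k$-th coordinate as $\theta_{k,j-1}+x_\beta\omega_\beta$. This defines a continuous map
\[
\chi_c:(0,1)\times[0,1]^{I(c)}\to Z,
\]
which parametrises $c$ by radicals on the open cube. Induction on the level gives two properties.
\begin{enumerate}
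\item[(Z1)] The metric pulled back by $\chi_c$ is $\approx dt^2+\sum_{\beta\in I(c)}\omega_\beta^2\,dx_\beta^2$.
\item[(Z2)] On each open face of the cube, $\chi_c$ is a coordinate projection followed by $\chi_{c'}$, for a cell $c'$ with $I(c')\subset I(c)$. For each forgotten coordinate, either $x_\beta\in\{0,1\}$ on the face, or $\omega_\beta=0$ on the face.
\end{enumerate}
By (Z2), the gluing of the cubes does not depend on $t$. Thus $Z\setminus\{0\}=(0,1)\times L$ with $L=Z\cap\{t=1/2\}$, and we also regard $\chi_c$ as a map from $[0,1]^{I(c)}$ to $L$.

\section{A normal form for the inner geometry of isolated singularities}\label{sec:normal}

\subsection{Wall systems}

\begin{definition}\label{def:walls}
A \textbf{wall system} on a closed smooth manifold $\Lambda$ consists of the following data.

First, there are smooth functions $\sigma_1,\dots,\sigma_r$ such that, at each point, the differentials of those $\sigma_j$ with $|\sigma_j|\le2$ are linearly independent. The set $\{|\sigma_j|\le1\}$ is the \textbf{$j$-th slab}, and $J(\zeta)$ is the set of indices of the slabs that contain $\zeta$.

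Second, for $\zeta\in\Lambda$ and $i\in J(\zeta)$, there is a continuous function $A_{i,\zeta}\ge0$ on $(0,1)\times[0,1]^{J(\zeta)}$. We require:
\begin{enumerate}
\item[(W1)] $A_{i,\zeta}$ depends only on $t$ and the $x_j$ with $j<i$. On the open cube it is given by radicals, and
\[
A_{i,\zeta}\lesssim t,\qquad |dA_{i,\zeta}|\lesssim|dt|+\sum_{j<i}A_{j,\zeta}\,|dx_j|.
\]
\item[(W2)] For $\zeta'$ near $\zeta$ and $i\in J(\zeta')$, the function $A_{i,\zeta'}$ is obtained from $A_{i,\zeta}$ as follows: for each $j\in J(\zeta)\setminus J(\zeta')$, set $x_j=0$ if $\sigma_j(\zeta')<0$, and $x_j=1$ if $\sigma_j(\zeta')>0$.
\end{enumerate}
\end{definition}

By (W2) and compactness, only finitely many functions $A_{i,\zeta}$ occur. Changing the coordinates one at a time, from the last to the first, we get from (W1) that
\begin{equation}\label{eq:lipA}
|A_{i,\zeta}(t,x)-A_{i,\zeta}(t,x')|\lesssim\sum_{j<i}A_{j,\zeta}(t,x)\,|x_j-x'_j|.
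\end{equation}

Fix an integer $N\ge1$ and a Riemannian metric $g_\Lambda$, and put
\[
\ep=t^N,\qquad g_0=dt^2+\ep^2g_\Lambda .
\]
A \textbf{profile} is a family $\lambda$ of continuous, piecewise $C^1$ functions $\lambda_j:(0,t_0]\times\Lambda\to[0,1]$, with $\lambda_j=0$ where $\sigma_j\le-1$ and $\lambda_j=1$ where $\sigma_j\ge1$. On the $i$-th slab it defines the continuous function $a_i[\lambda](t,\zeta)=A_{i,\zeta}(t,\lambda(t,\zeta))$. The associated metric is
\[
g[\lambda]=g_0+\sum_i(a_i[\lambda]+\ep)^2\,d\lambda_i^2 .
\]
The \textbf{standard profile} is $u_j=\varphi(\sigma_j)$, where $\varphi(s)=\med(0,(1+s)/2,1)$.

\begin{theorem}\label{thm:normal}
Let $(X,0)$ be a semialgebraic germ with an isolated singularity and link $\Lambda$. There is a wall system on $\Lambda$ such that, for all large $N$, the germ $X\setminus\{0\}$ is inner bi-Lipschitz equivalent to the germ of $((0,t_0]\times\Lambda,g[u])$ at $t=0$.

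If $X$ is compact and smooth off $0$, then $X\setminus\{0\}$ is inner bi-Lipschitz equivalent to the union of this cylinder and $X_{\rm ext}$ along $\Lambda$.
\end{theorem}

\subsection{Proof of the normal form}

Replace $X$ by the graph of $t=|x|$. By Proposition~\ref{prop:tower}, we may identify it with a tower $Z$ for $t\le t_0$. The cubes of $Z$ degenerate along their faces. We remove this degeneration by thickening every cell to width $\ep$ in the missing directions. We then use Proposition~\ref{prop:haupt} to see that the thickening does not change the Lipschitz type.

\medskip
\noindent\textbf{Step 1. A polyhedron with product bands.}
For $\beta=(k,j)$, let $\mu_\beta$ be the $k$-th coordinate minus $(\theta_{k,j-1}+\theta_{k,j})/2$. Let $z=\chi_c(x)\in L$ lie in the cell $c$. Let $F(z)$ be the closed face of $[0,1]^{I(c)}$ on which the coordinate $\beta$ is $0$, free or $1$, according as $x_\beta<1/2$, $x_\beta=1/2$ or $x_\beta>1/2$. Put $Q(z)=\chi_c(F(z))$.

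Suppose that $z'\in c'$ is near $z$. Then the cube coordinates of $z'$ are near those of a point of $\chi_{c'}^{-1}(z)$, and $F(z')$ lies in the closure of the open face containing that point. By (Z2),
\begin{equation}\label{eq:usc}
\chi_{c'}|_{F(z')}\text{ is a coordinate projection into }F(z),\text{ followed by }\chi_c .
\end{equation}
In particular $Q(z')\subset Q(z)$. Therefore the set
\[
D_\beta=\{z\in L:\ \mu_\beta(z)=0,\ \omega_\beta\not\equiv0\text{ on }Q(z)\}
\]
is compact. It lies in $\{\omega_\beta>0\}$, since $Q(z)\subset\bar c$.

Triangulate $L$ semialgebraically, compatibly with the cells and with the signs of the $\mu_\beta$, and identify $L$ with the resulting polyhedron. Each $D_\beta$ is a subcomplex. After subdividing, choose functions $w_\beta:L\to[0,1]$ that are linear on simplices, vanish exactly on $\{\omega_\beta=0\}$, and equal $1$ on the closed star of $D_\beta$. Consider the compact polyhedron
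\[
P=\{(z,(s_\beta)_\beta):\ z\in L,\ |s_\beta|\le w_\beta(z),\ s_\beta=w_\beta(z)\sgn\mu_\beta(z)\text{ if }\mu_\beta(z)\ne0\}.
\]
For $0<\gamma<1$ and $0\le\delta\le1/2$, consider the function
\[
(x,s)\mapsto(1-2\delta)\,\varphi(s/\gamma)+\delta x+\delta(1+s)/2
\]
on the arc $\{(x,s)\in[0,1]\times[-1,1]: s=\sgn(x-1/2)\text{ if }x\neq1/2\}$. It sends the ends of the arc to $0$ and $1$, and for $\delta>0$ it is a homeomorphism onto $[0,1]$.

Given $(z,s)\in P$ with $z=\chi_c(x)\in c$, apply this function to the pairs $(x_\beta,s_\beta/w_\beta(z))$, for $\beta\in I(c)$, and then apply $\chi_c$. By (Z2), this defines a continuous semialgebraic map $p_\delta:P\to L$. For $\delta>0$ it is bijective over each cell, so it is a homeomorphism. The map $p_{1/2}$ does not depend on $\gamma$.

\medskip
\noindent\textbf{Step 2. Smooth walls.}
Give $\Lambda=X\cap\{t=t_0\}$ a semialgebraic smooth triangulation. By Theorem~\ref{thm:SY}, the homeomorphism $p_{1/2}:P\to L\cong\Lambda$ is isotopic to a PL homeomorphism. This makes $P$ a PL manifold with a smoothing.

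Let $C_\beta=\{(z,s)\in P: z\in D_\beta,\ s_\beta=0\}$. Since $w_\beta=1$ near $D_\beta$, a neighbourhood of $C_\beta$ is a PL product $\Sigma_\beta\times(-1,1)$. Its second coordinate is $s_\beta$, and the other $s_{\beta'}$ do not depend on that coordinate. Call a smoothing \emph{adapted} at a point if, near the point, it is a product with respect to all those $s_\beta$ for which the point lies in $C_\beta$. This is an open condition.

A smoothing that is adapted near a closed set $T$ is concordant, relative to $T$, to one that is adapted everywhere. We prove this by induction on the dimension. By Theorem~\ref{thm:CH}, first make the smoothing a product with respect to $s_\beta$ near $C_\beta$. Then apply the induction hypothesis to $\Sigma_\beta$ with the remaining coordinates, and extend the concordance. The result is adapted near $T\cup C_\beta$. Repeat this for each $\beta$.

So, after a piecewise differentiable isotopy, we may identify $P$ with $\Lambda$ in such a way that $(s_\beta)_{\beta\in J}$ is a smooth submersion near $\bigcap_{\beta\in J}C_\beta$, for every $J$. Extend each $s_\beta$ from a small neighbourhood of $C_\beta$ to a smooth function on $\Lambda$. For generic extensions, the zero sets are regular and in general position. Divide the extensions by a small $\gamma$ to get functions $\sigma_\beta$, and order them by increasing level. They satisfy the independence condition of Definition~\ref{def:walls}, and $\sigma_\beta=s_\beta/\gamma$ near
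\[
S_\beta=\{(z,s)\in P: z\in D_\beta,\ |s_\beta|\le\gamma\}.
\]

\medskip
\noindent\textbf{Step 3. The widths.}
Let $\zeta=(z,s)$ with $z\in c$. Define $\xi_\zeta:[0,1]^{J(\zeta)}\to Q(z)$ by evaluating $\chi_c$ as follows. For $\beta\in I(c)$, keep the coordinate $x_\beta$ if $\zeta\in S_\beta$. Otherwise use the value $1$ if $s_\beta>0$, and $0$ if $s_\beta\le0$. In the latter cases, either $\varphi(s_\beta/(\gamma w_\beta))$ equals this value near $\zeta$, or $\omega_\beta\equiv0$ on $Q(z)$ and the value is irrelevant. Hence
\[
p_0(\zeta)=\xi_\zeta(u(\zeta)).
\]
Put $A_{\beta,\zeta}(t,x)=\omega_\beta(t,\xi_\zeta(x))$ if $\zeta\in S_\beta$, and $A_{\beta,\zeta}=0$ at the other points of the slab.

The function $\omega_\beta$ is inner Lipschitz on the tower of the preceding level. So (W1) follows from (Z1) and (Z2). For (W2), we use \eqref{eq:usc}. The only case to check is that $\zeta\in S_\beta$ and that a nearby point $\zeta'=(z',s')$ is not in $S_\beta$. If $|s'_\beta|>\gamma$, then $\beta\notin J(\zeta')$ and $x_\beta$ is frozen as (W2) requires. Otherwise $z'\notin D_\beta$. Then $\omega_\beta\equiv0$ on $Q(z')$, so the restriction of $A_{\beta,\zeta}$ is zero and nothing depends on $x_\beta$. We have thus defined a wall system.

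Put $p(t,\zeta)=(t,p_0(\zeta))\in Z$ and $a_\beta=\omega_\beta\circ p$. If $g_P$ denotes the polyhedral metric, then
\[
g[u]\approx dt^2+\ep^2g_P+\sum_\beta\mathbf{1}_{S_\beta}\,a_\beta^2\,ds_\beta^2 .
\]
By (Z1), the map $p$ is inner Lipschitz for $g[u]$.

\medskip
\noindent\textbf{Step 4. A uniform triangulation of the model.}
Cut $P$ along the simplices of $L$ and the hyperplanes $s_\beta=\pm\gamma$. We get finitely many convex polytopes of top dimension. Each is a product $\Pi=\Pi_0\times[-\gamma,\gamma]^J$, where $J=\{\beta:\Pi\subset S_\beta\}$.

Cut $(0,t_0]\times\Pi$ into boxes as follows. First cut $(0,t_0]$ into dyadic intervals of length $\approx\ep$. Then, for $\beta\in J$ in increasing order, cut each piece into $2^k$ equal parts in the direction $s_\beta$, where $2^k\approx1+a_\beta/\ep$ on that piece. This is possible because, by (W1), the oscillation of $a_\beta$ on the piece is $\lesssim\ep$. In its normalised affine coordinates, each box has a metric $\approx\ep^2$ times the Euclidean one.

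Boxes that meet have comparable values of $\ep$ and of $a_\beta+\ep$. Also, $a_\beta=0$ on any polytope that meets $S_\beta$ and lies in $\{|s_\beta|\le\gamma\}$ without lying in $S_\beta$. Hence boxes that meet have comparable sides along their common faces. So, in normalised coordinates, the intersections of a box with its neighbours form one of finitely many configurations. Subdivide the faces accordingly, in order of decreasing dimension, and then cone from barycentres. Only finitely many shapes arise. We obtain a uniform triangulation of $((0,t_0]\times P,g[u])$ at scale $\ep$.

\medskip
\noindent\textbf{Step 5. Comparison with $X$.}
Take $N$ as in Lemma~\ref{lem:whitney}, and consider the semialgebraic homeomorphism
\[
h(t,\zeta)=(t,p_{\ep(t)}(\zeta)).
\]
Its inner distance from $p$ is $\lesssim\ep$. We check the hypotheses of Proposition~\ref{prop:haupt} for the two uniform triangulations. Condition (b) holds because $h$ is a fixed semialgebraic map. Since $p$ is inner Lipschitz, the image of a box has inner diameter $\lesssim\ep$, and so it meets boundedly many simplices.

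Conversely, suppose that $h$ maps two points of $(0,t_0]\times\Pi$ into one simplex. Their images under $p$ are at inner distance $\lesssim\ep$. For $\beta\in J$, the height above the lower graph of $\beta$, truncated to $[0,\omega_\beta]$, is an inner Lipschitz function on $Z$. Its composite with $p$ equals $a_\beta u_\beta$ on $\Pi$. Therefore $t$, $a_\beta$ and $a_\beta u_\beta$ each differ by $\lesssim\ep$ at the two points. So $u_\beta$ differs by $\lesssim\ep/(a_\beta+\ep)$, which is comparable to the side of a box. This proves (a).

Proposition~\ref{prop:haupt} and Remark~\ref{rem:germs} give a bi-Lipschitz homeomorphism of the complexes at bounded distance from $h$. It changes $\ep$ by a bounded factor, so it is inner bi-Lipschitz from $g[u]$ to $X$.

In the compact case, take the triangulation of $\Lambda$ in Step 2 from a semialgebraic smooth triangulation of $X_{\rm ext}$. Attach $X_{\rm ext}$ by the PL homeomorphism of Step 2. Extend $h$ over $X_{\rm ext}$, using in a collar the semialgebraic isotopies given by $p_\delta$ and by Theorem~\ref{thm:SY}, and apply Proposition~\ref{prop:haupt} globally. The piecewise differentiable isotopy of Step 2 is absorbed in a collar as well. This completes the proof of Theorem~\ref{thm:normal}. \qed

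\section{Folding by rational functions}\label{sec:fold}

In this section, $Y\subset\R^n$ is a real algebraic set with an isolated singularity at $0$ and link diffeomorphic to $\Lambda$. We fix a wall system on $\Lambda$ and an integer $N$. Put $t=|y|^2$ and $U=Y\cap\{0<t\le t_0\}$. Functions on $U$ are germs at $t=0$, and $C$ denotes constants that may change from line to line.

By a partition of unity, choose vector fields $\partial_i$ on $\Lambda$ such that $d\sigma_j(\partial_i)=\delta_{ij}$ wherever $|\sigma_j|\le2$. For $\tau\in\R^r$, let $\mathrm{Fl}^\tau$ be the composite of their flows for the times $\tau_1,\dots,\tau_r$.

\subsection{A thin algebraic horn}

By Hironaka's theorem \cite{Hi}, there is a nonsingular real algebraic set $M$ with a proper birational map to the Zariski closure of $U$, which is an isomorphism over $U$ and has the following property. The set $\{t=0\}\subset M$ is a union of nonsingular hypersurfaces $E_1,\dots,E_k$ with normal crossings, and $t$ is locally a monomial times a unit.

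Let $g_M$ be the metric of $M$, with norm $\|\cdot\|$. Sizes of forms on $U$ refer to this norm. We write $f=O_1(t^\alpha)$ if $|f|+\|df\|\lesssim t^\alpha$, and use the same notation on submanifolds.

Let $\Reg$ be the ring of quotients of polynomials whose denominators have no zeros on $U$. Let $v_l$ be a vector of generators of the ideal of $E_l$, and let $\rho_l=|v_l|^2\in\Reg$. Adjoin square roots formally:
\[
\Rt=\Reg[\sqrt{\rho_1},\dots,\sqrt{\rho_k}].
\]
An element $F\in\Rt$ has $2^k$ \textbf{conjugates} $F^\nu$, one for each choice $\nu$ of signs of the roots. All of them are real functions on $U$, and their sum lies in $\Reg$. We write $F$ also for the conjugate in which all roots are positive.

\begin{lemma}\label{lem:horn}
There is a smooth map $\pi:U\to\Lambda$ such that $(t,\pi)$ identifies $U$ with $(0,t_0]\times\Lambda$, and such that:
\begin{enumerate}
\item[(i)] $\pi^*g_\Lambda\lesssim g_M$, with $\pi^*g_\Lambda\approx g_M$ along the levels of $t$, and $dt^2+\ep^2g_M\approx g_0$;
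\item[(ii)] on the $i$-th slab, $\sigma_i$ coincides with an element of $\Rt$ whose absolute value is at least $1/2$ off the slab.
\end{enumerate}
\end{lemma}

\begin{proof}
Cut $M\cap\{t\le t_0\}$ open along the $E_l$. We get a compact manifold with corners $M^+$. It is smoothly embedded in Euclidean space by the coordinates of $M$ and the vectors $v_l/\sqrt{\rho_l}$. By the Weierstrass theorem, the elements of $\Rt$ that are smooth on $M^+$ are dense in $C^\infty(M^+)$.

Take a vector field $V$ on $M^+$ that points strictly inwards along all faces over $t=0$. Since $t$ is locally a monomial in the boundary coordinates times a unit, we have $dt(V)\approx\|dt\|\gtrsim t$ for small $t$. Following $V$ up to the level $t_0$ defines a smooth submersion $\pi:M^+\to\Lambda$. Its kernel is spanned by $V$, which is uniformly transverse to the levels of $t$. This gives the first two assertions of (i), and also $\|\cdot\|\lesssim|d\pi|+|dt|/t$. Since $\ep\le t$, the last assertion follows.

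Approximate $\sigma_i\circ\pi$ on $M^+$ by $\tilde\sigma_i\in\Rt$, and put $\tau_i=\tilde\sigma_i-\sigma_i\circ\pi$. The map $\mathrm{Fl}^\tau\circ\pi$ is $C^1$-close to $\pi$, so its kernel is again spanned by an inward vector field. It satisfies both (i) and (ii).
\end{proof}

Let $\Rad$ be the smallest ring of functions on $U$ that contains $\Reg$ and is closed under inverses of nowhere zero functions and positive roots of positive functions. Its elements are Nash, so they and their derivatives are $O(t^{-C})$. Let $\App$ be the ring of $C^1$ functions that agree, for every $\alpha$, with some element of $\Rad$ up to $O_1(t^\alpha)$. It is closed under inverses and roots of functions that are $\ge t^C$.

\begin{lemma}\label{lem:cutoff}
Given two disjoint closed semialgebraic subsets of $U$, there is a function in $\App$ with values in $[0,1]$ that is $0$ on the first and $1$ on the second.
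\end{lemma}

\begin{proof}
Embed $U$ as a closed set by $(y,1/t)$. Mostowski's separation theorem \cite[Section~2.7]{BCR} gives $f\in\Rad$ that is negative on the first set and positive on the second. After dividing by a power of $t$, we have $f\ge1$ on the second set.

For $f'\in\Rad$, the function $\max(f',0)^3$ lies in $\App$, since it is approximated by $((f'+\sqrt{f'^2+t^{2\ell}})/2)^3$ for large $\ell$. So we may compose $f$ with a monotone $C^2$ cubic spline that is $0$ on $(-\infty,0]$ and $1$ on $[1,\infty)$.
\end{proof}

\subsection{Rational ridges along a wall}

Fix $i$, and let $\sigma\in\Rt$ be the element given by Lemma~\ref{lem:horn}(ii).

\begin{definition}
An element $F\in\Rt$ is a \textbf{selector of order $\alpha$}, where $\alpha>0$, if:
\begin{enumerate}
\item[(S1)] its conjugates other than $F$ have no zeros;
\item[(S2)] $0$ is a regular value of $F$, the zero set $\Sigma(F)$ satisfies $\sigma|_{\Sigma(F)}=O_1(t^\alpha)$, and $\Sigma(F)$ meets all orbits of $\partial_i$ across the slab in the same positive number of points.
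\end{enumerate}
\end{definition}

Thus $\Sigma(F)$ is transverse to $\partial_i$ and consists of parallel copies of the wall $\{\sigma=0\}$. We call them \textbf{sheets}, and order them along the orbits.

\begin{lemma}\label{lem:selector}
Let $f_1,\dots,f_q\in\Rad$ and $\alpha>0$. There are a selector $F$ of order $\alpha$ and elements $G_j\in\Rt$ such that $(G_j-f_j)|_{\Sigma(F)}=O_1(t^\alpha)$.
\end{lemma}

\begin{proof}
We use a \emph{doubling} operation. Suppose that $F$ satisfies (S2), that $R\in\Rt$ is positive on $\Sigma(F)$, and that $d\ge1$ is an integer. For large $\ell$, put
\[
F'=F^{2d}-t^{2d\ell}R .
\]
In a tube of radius $t^C$ around $\Sigma(F)$, we have $R>0$, and $F/R^{1/2d}$ is a transverse coordinate. Outside the tube, $|F|\ge t^{C}$ for a larger $C$. So $\Sigma(F')$ lies in the tube and is given by $F/R^{1/2d}=\pm t^\ell$. Each sheet is replaced by two sheets, at $C^1$ distance $O(t^{\ell-C})$ from it. Consequently, for large $\ell$:
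\begin{enumerate}
\item[(a)] $F'$ satisfies (S2), and any finitely many given Nash functions that are $O_1(t^\alpha)$ on $\Sigma(F)$ are also $O_1(t^\alpha)$ on $\Sigma(F')$;
\item[(b)] on $\Sigma(F')$ we have $R^{1/d}=(F/t^\ell)^2$, and the right side lies in $\Rt$;
\item[(c)] if $F^\nu$ has no zeros, or if $R^\nu<0$, then $F'^\nu$ has no zeros.
\end{enumerate}

Start from $F=\sigma$, and double with $d=1$ and $R=\sqrt{\rho_l}$, for $l=1,\dots,k$. By (a) and (c), we get a selector of any prescribed order. This proves the lemma when all $f_j$ lie in $\Reg$.

We continue by induction on the number of operations needed to build the $f_j$ from $\Reg$, proving the statement for all $\alpha$ at once. Each operation loses an order that depends only on the functions involved. So it suffices to start from approximations of a higher order. Sums and products need no change of selector. Suppose that $G$ approximates $f$ on $\Sigma(F)$. If $f$ has no zeros, then $G/(G^2+t^\ell)$ lies in $\Rt$ and approximates $1/f$. If $f>0$, then $G>0$ on $\Sigma(F)$, and we double with $R=G$. By (b) we obtain an approximation of $f^{1/d}$, and by (a) the earlier approximations remain valid.
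\end{proof}

Call a form \textbf{negligible} if it is $\lesssim t^{N+1}\|\cdot\|$. By Lemma~\ref{lem:horn}(i), it is then $\lesssim t\,|\cdot|_{g_0}$. We abbreviate $\mathfrak{n}=t\,|\cdot|_{g_0}$.

\begin{proposition}\label{prop:fold}
Let $b\in\App$ satisfy $\ep\le b\lesssim t$. There are $z\in\Reg\otimes\C$ with $|z|\lesssim t$, and $\lambda\in\App$ with values in $[0,1]$, such that:
\begin{enumerate}
\item[(F1)] $\lambda=0$ where $\sigma_i\le-1$, $\lambda=1$ where $\sigma_i\ge1$, and $dz$ is negligible off the slab;
\item[(F2)] $d\lambda=\kappa\,(d\sigma_i+e)+e'$ on the slab, where $\kappa\ge0$ and $e,e'$ are negligible;
\item[(F3)] $|dz|+|db|+\mathfrak{n}\approx b\,|d\lambda|+|db|+\mathfrak{n}$ on the slab.
\end{enumerate}
\end{proposition}

\begin{proof}
Changing $b$ by $O_1(t^{N+1})$ does not affect the conclusion, so we may assume that $b\in\Rad$ and $b\gtrsim\ep$. Lemma~\ref{lem:selector} gives a selector $F$ of order $N+1$, with sheets $\Sigma_1,\dots,\Sigma_q$, and an element $G\in\Rt$ such that $G-b=O_1(t^{N+1})$ on the sheets. Let $\eta=t^\ell$ with $\ell$ large. The constants $C$ below do not depend on $\ell$. Define
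\[
z=\sum_\nu\frac{\eta\,G^\nu}{F^\nu+\rmi\eta}.
\]
No denominator vanishes, because all conjugates are real. The sum is invariant under changes of signs, so $z\in\Reg\otimes\C$. By (S1), all terms but one are $O_1(\eta t^{-C})$. So it suffices to study the remaining term
\[
z^+=\frac{G}{v+\rmi},\qquad v=F/\eta .
\]

Put $H(v)=W/(1+W)$, where $W=v+\sqrt{1+v^2}$. This function increases from $0$ to $1$, and $H'(v)\approx1/(1+v^2)$. Let $v_j=\pm v$, with the sign chosen so that $v_j$ increases along $\partial_i$ at $\Sigma_j$. Let $\mathbf{1}_j$ be the indicator function of the positive side of $\Sigma_j$. By Lemma~\ref{lem:cutoff}, take $\chi_j\in\App$, independent of $\ell$, that equals $1$ in a tube of radius $t^C$ around $\Sigma_j$ and is supported in a slightly larger tube. The larger tubes are taken disjoint and inside the slab. Define
\[
\lambda=\frac1q\sum_{j=1}^q\bigl(\chi_jH(v_j)+(1-\chi_j)\mathbf{1}_j\bigr).
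\]
This function lies in $\App$: apply Lemma~\ref{lem:cutoff} to the two sides of $\Sigma_j$ outside the smaller tube. It also takes the values required in (F1).

Where $|F|\ge\eta^{1/3}$, the quantities $z^+$, $dz^+$ and $d\lambda$ are $O(\eta^{1/3}t^{-C})$. So all assertions hold there, with $\kappa=0$.

A point with $|F|\le\eta^{1/3}$ lies within $\eta^{1/3}t^{-C}$ of some sheet $\Sigma_j$. There we have $\eta\,dv=dF-\ell F\,dt/t$, which is within $O(\eta^{1/3}t^{-C})$ of the value of $dF$ at the nearest point of the sheet. By (S2), it follows that
\[
dv_j=\mu\,\xi,\qquad \xi=d\sigma_i+e,\qquad \mu\ge t^C/\eta,
\]
with $e$ negligible. This gives (F2), and also $|d\lambda|\approx\mu|\xi|/(1+v^2)$.

In the same way, $G-b=O(t^{N+1})$ there, so $|z|\lesssim t$. Also $d(G-b)=\mu'\xi+e''$, with $\mu'=O(t^{-C})$ and $e''$ negligible. Hence
\[
dz^+=\Bigl(\mp\frac{G\mu}{(v+\rmi)^2}+\frac{\mu'}{v+\rmi}\Bigr)\xi+\frac{db+e''}{v+\rmi}.
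\]
Since $|v|\le\eta^{-2/3}$, the ratio of the second term in the bracket to the first is $O(\eta^{1/3}t^{-C})$. So the first summand has absolute value $\approx b\,|d\lambda|$. This gives (F3).
\end{proof}

\subsection{Realising a wall system}

Cover $\Lambda$ by finitely many neighbourhoods $O_\zeta$ on which (W2) holds. The cover of $M^+$ by the sets $\pi^{-1}(O_\zeta)$ is refined by finitely many Euclidean balls. So Lemma~\ref{lem:cutoff} gives a subordinate partition of unity $(\chi_\zeta)$ in $\App$. Let $\delta=t^\ell$ with $\ell$ large. For any profile $\lambda$, put
\[
b_i[\lambda]=\ep+\sum_{\zeta:\,i\in J(\zeta)}\chi_\zeta\,A_{i,\zeta}\bigl(t,\delta+(1-2\delta)\lambda\bigr).
\]
This function depends only on $\lambda_1,\dots,\lambda_{i-1}$. It lies in $\App$ if they do, because $A_{i,\zeta}$ is given by radicals and is evaluated at distance at least $\delta$ from the boundary of the cube.

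On the $i$-th slab, the $\chi_\zeta$ in the sum add up to $1$. By (W2) and \eqref{eq:lipA}, each term $A_{i,\zeta}(\dots)$ equals $a_i[\lambda]+O(\delta)$ on the support of $\chi_\zeta$. So the contribution of the $d\chi_\zeta$ to $db_i$ is negligible. Writing $b_i=b_i[\lambda]$ and using (W1), we obtain on the slab
\begin{equation}\label{eq:b}
b_i\approx a_i[\lambda]+\ep,\qquad |db_i|\lesssim|dt|+\sum_{j<i}b_j\,|d\lambda_j|+\mathfrak{n}.
\end{equation}

\begin{lemma}\label{lem:profile}
Let $\lambda$ be a profile that is $C^1$ on each of the closed pieces into which the hypersurfaces $\sigma_j=\pm1$ cut $U$. Suppose that each $\lambda_i$ satisfies \textup{(F2)} up to an additional error $\lesssim|dt|/t$. Then, for small $t_0$, there is an inner bi-Lipschitz homeomorphism $\Theta:(U,g[\lambda])\to(U,g[u])$. It preserves $t$, and it is the identity on every level on which $\lambda=u$.
\end{lemma}

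\begin{proof}
Put
\[
x_i=\frac{\ep u_i+b_i\lambda_i}{\ep+b_i},\qquad\Theta(t,\zeta)=\bigl(t,\mathrm{Fl}^{2(x-u)}(\zeta)\bigr).
\]
Then $u_i\circ\Theta=x_i$. Also $x_i=u_i$ where $|\sigma_i|\ge1$, and $0<x_i<1$ elsewhere. So $\Theta$ preserves each stratum defined by the signs of the functions $\sigma_j\pm1$, and it moves points along paths within the strata.

We have $b_j|x_j-\lambda_j|\le\ep$. By (W2), \eqref{eq:lipA} and \eqref{eq:b}, it follows that $a_i[u]\circ\Theta+\ep\approx b_i$. Therefore
\[
\Theta^*g[u]\approx\Theta^*g_0+\sum b_i^2\,dx_i^2,\qquad g[\lambda]\approx g_0+\sum b_i^2\,d\lambda_i^2 .
\]
Consider the seminorms
\[
m_i=|dt|+\mathfrak{n}+\sum_{j\le i}\bigl(\ep|du_j|+b_j|d\lambda_j|\bigr),\qquad
m_i'=|dt|+\mathfrak{n}+\sum_{j\le i}b_j|dx_j| .
\]
On the $i$-th slab,
\[
(\ep+b_i)\,dx_i=\ep\,du_i+b_i\,d\lambda_i+(u_i-x_i)\,d\ep+(\lambda_i-x_i)\,db_i .
\]
By \eqref{eq:b}, the last two terms are $\lesssim m_{i-1}$. By (F2), up to errors $\lesssim m_0$, the first two terms are nonnegative multiples of the same form $d\sigma_i+e$. So they do not cancel, and induction gives $m_i\approx m'_i$ for all $i$.

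By the formula for $\Theta$, each of the norms $|\cdot|_{g_0}$ and $|\cdot|_{\Theta^*g_0}$ is $\lesssim$ the other plus $\ep\sum(|du_i|+|dx_i|)$. The term $\mathfrak{n}=t\,|\cdot|_{g_0}$ can be absorbed for small $t$. We conclude that $\Theta^*g[u]\approx g[\lambda]$.

In particular, $\Theta$ is a proper local diffeomorphism of each stratum of each level, hence a covering. It is homotopic to the identity of the stratum, so it is bijective. Thus $\Theta$ is an inner bi-Lipschitz homeomorphism.
\end{proof}

\begin{theorem}\label{thm:rational}
There is a map $\Phi:U\to\R^l$ with components in $\Reg$ and with $|\Phi|\lesssim t$, such that $(U,dt^2+|d\Phi|^2)$ is inner bi-Lipschitz equivalent to $(U,g[u])$. The equivalence can be taken to be the identity near the level $t_0$.
\end{theorem}

\begin{proof}
For $i=1,\dots,r$ in turn, apply Proposition~\ref{prop:fold} to the $i$-th wall and to $b=b_i[\lambda]\in\App$. This function involves only the $\lambda_j$ already constructed. We obtain $z_i$ and $\lambda_i$. Let $\iota$ be the vector of coordinates of $M$, and put
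\[
\Phi=(\ep\iota,z_1,\dots,z_r).
\]
By Lemma~\ref{lem:horn}(i), $dt^2+|d(\ep\iota)|^2\approx g_0$. By (F1), (F3), \eqref{eq:b} and induction on $i$,
\[
g_0+\sum_{j\le i}|dz_j|^2\approx g_0+\sum_{j\le i}b_j^2\,d\lambda_j^2 .
\]
Hence $dt^2+|d\Phi|^2\approx g[\lambda]$.

Now replace $\lambda$ by $(1-\vartheta)\lambda+\vartheta u$, where $\vartheta=\vartheta(t)$ is $0$ for $t\le t_0/4$, is $1$ for $t\ge t_0/2$, and satisfies $|\vartheta'|\lesssim1/t$. This changes $g[\lambda]$ only on a compact set, so it does not change its equivalence class. Lemma~\ref{lem:profile} applies to the new profile and completes the proof.
\end{proof}

\section{Algebraic realisation of inner Lipschitz geometries}\label{sec:proofs}

\subsection{From rational maps to algebraic sets}

The Zariski closure of the graph of $\Phi$ may have unwanted real points over the origin. A small perturbation removes them.

\begin{proposition}\label{prop:alg}
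Let $Y$ and $\Phi$ be as in Theorem~\ref{thm:rational}. There are a real algebraic set $Y'\subset\R\times\R^n\times\R^l$ and a semialgebraic homeomorphism $\Psi:(Y,0)\to(Y',0)$ such that
\[
\Psi=(t,0,\Phi)+O_1(t^{N+1})\quad\text{on }U.
\]
At each nonsingular point $y\ne0$ of $Y$, the set $Y'$ is nonsingular at $\Psi(y)$ and $\Psi$ is a local Nash diffeomorphism. If $Y$ is defined by a polynomial map with a weakly isolated singularity, then so is $Y'$.
\end{proposition}

\begin{proof}
Write $Y=V(f)$, where $f$ is the given map or a list of generators of the ideal of $Y$. Write $\Phi=p/q$ with polynomials $p,q$, where $q\ge0$ everywhere and $q>0$ on $U$. For $h\in\{f,p,q\}$, put
\[
\hat h(\tau,v)=\tau^Dh(v/\tau^{N+2}).
\]
Take $D$ so large that these are polynomials divisible by $\tau$. For large $\ell$, define $Y'$ in the coordinates $(\tau,v,w)$ by
\[
|v|^2=\tau^{2N+5},\qquad\hat f=0,\qquad(\hat q+\tau^{2\ell}+|w|^{2\ell})\,w=\hat p .
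\]
There is no solution with $\tau<0$, and the origin is the only solution with $\tau=0$.

For $\tau>0$, use $y=v/\tau^{N+2}$ as a coordinate. Up to positive factors, the first two equations are $\tau=|y|^2$ and $f(y)=0$. The third has a unique solution $w$, and this solution is nondegenerate, because $w\mapsto(c+|w|^{2\ell})w$ is a diffeomorphism of $\R^l$ for $c>0$. This defines a bijection $\Psi:Y\to Y'$. It also shows that the rank of the equations at $\Psi(y)$ exceeds the rank of $f$ at $y$ by $l+1$, which gives the last two assertions.

On $U$ we have
\[
w=\Phi\cdot\frac{\hat q}{\hat q+t^{2\ell}+|w|^{2\ell}},\qquad \hat q\ge t^C .
\]
So $|w|\le|\Phi|\lesssim t$, and differentiation gives $w-\Phi=O_1(t^{2\ell-C})$. Finally, $v=t^{N+2}y=O_1(t^{N+1})$. Thus $\Psi$ has the stated form. Since $\tau=|y|^2$, it is a homeomorphism.
\end{proof}

\subsection{Proofs of the main theorems}

\begin{proof}[Proof of Theorem~\ref{thm:flex}]
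Theorem~\ref{thm:normal} gives a wall system on the common link and an integer $N$ such that $X\setminus\{0\}$ is inner bi-Lipschitz equivalent to the model $g[u]$. Take $\Phi$ from Theorem~\ref{thm:rational} and $Y'$ from Proposition~\ref{prop:alg}. The difference $d\Psi-d(t,0,\Phi)$ is negligible, and $dt^2+|d\Phi|^2\gtrsim g_0$. So $\Psi$ pulls the metric of $Y'$ back to a metric $\approx dt^2+|d\Phi|^2$.

Hence $Y'\setminus\{0\}$ and $X\setminus\{0\}$ are inner bi-Lipschitz equivalent near the origin. The equivalence extends continuously to the origin, and it remains inner bi-Lipschitz.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The sufficiency in (i), and the first assertion of (ii), follow from Theorems~\ref{thm:AK} and~\ref{thm:flex}. Suppose that $f:\R^n\to\R^k$ and that $n-k$ is even. If $k$ is odd, replace $f$ by $(x,s)\mapsto(f(x),s)$. Then both dimensions are even, so $f$ is a mixed polynomial map.

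Conversely, suppose that $X$ is homeomorphic to an algebraic germ $Y$ with an isolated singularity. The link of $Y$ bounds the preimage of a small ball in a resolution. The homeomorphism embeds a small link of $Y$ as a bicollared hypersurface in $X\setminus\{0\}$. The region between it and the link of $X$ is a compact topological cobordism. Stiefel--Whitney numbers are invariants of topological cobordism, so those of the link of $X$ vanish. By Thom's theorem, this link bounds.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:infty}]
Let $S$ be the given submanifold. By Theorem~\ref{thm:AK}(iii), it is Nash diffeomorphic to a nonsingular real algebraic set $V$. If $S$ is compact, we are done. Otherwise, we may assume that neither $S$ nor $V$ contains the origin. Let $j(x)=x/|x|^2$, and put
\[
X=j(S)\cup\{0\},\qquad Y=j(V)\cup\{0\}.
\]
These sets are compact. The set $Y$ is algebraic and nonsingular off $0$, and $X_{\rm ext}$ is diffeomorphic to $Y_{\rm ext}$.

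Use this diffeomorphism to identify the links, and repeat the proof of Theorem~\ref{thm:flex}. This time apply the last assertions of Theorems~\ref{thm:normal} and~\ref{thm:rational}. We obtain a compact algebraic set $Y'$, nonsingular off $0$, and a global inner bi-Lipschitz homeomorphism $h:(X,0)\to(Y',0)$.

The inner distance to the origin is comparable to the norm near $0$, so $|h(x)|\approx|x|$. The inversion $j$ is conformal with factor $|x|^{-2}$. Hence $j\circ h\circ j:S\to j(Y'\setminus\{0\})$ is inner bi-Lipschitz. The target stays away from the origin. So it is inner bi-Lipschitz equivalent to
\[
\{(w,s): s|w|^2=1,\ sw\in Y'\},
\]
which is a nonsingular real algebraic set.
\end{proof}

\section{Further examples and remarks}\label{sec:examples}

The first example shows that bordism imposes no condition on the individual scales of a germ.

\begin{example}
For a compact Nash manifold $\Lambda\subset\R^n$ and a rational $\beta\ge1$, consider the horn $\{(t,t^\beta x):t\ge0,\ x\in\Lambda\}$. No horn over $\R P^2$ is homeomorphic to an algebraic germ with an isolated singularity. But join two such horns at the origin, with exponents $\beta\neq\beta'$. The two nonzero bordism classes now live at different scales. Nevertheless, by Theorem~\ref{thm:main}, the union is inner bi-Lipschitz equivalent to an algebraic germ with an isolated singularity.
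\end{example}

\begin{example}
Let $\Lambda\subset\R^n$ be a closed orientable Nash $3$-manifold. Let $p_1,\dots,p_s$ be arbitrary Nash maps from $\Lambda$ to Euclidean spaces, and let $1\le\beta_1<\dots<\beta_s<\beta$ be rational. The germ
\[
\{(t,t^{\beta_1}p_1(x),\dots,t^{\beta_s}p_s(x),t^\beta x):t\ge0,\ x\in\Lambda\}
\]
has an isolated singularity, whatever the critical points of the $p_i$ are. Since $\Lambda$ bounds a parallelizable manifold, this germ is inner bi-Lipschitz equivalent to $V(f)$ for a mixed polynomial map $f:\C^{k+2}\to\C^k$ with a weakly isolated singularity. By contrast, the inner geometry of a normal complex surface is tied to a decomposition of its link into Seifert pieces \cite{BNP}.
\end{example}

\begin{example}\label{ex:outer}
Theorem~\ref{thm:main} is false for the outer metric. Let $X$ be the union of the half-branches $y=0$ and $y=x^2$, with $x\ge0$. Its link bounds, and the two half-branches have contact order $2$. A real algebraic curve germ with two half-branches is a single real branch, parametrised by $s\mapsto(s^k,\dots)$ with $k$ its multiplicity. The contact order of its two halves is $1$ if $k$ is odd. It is $j/k$ with $j$ odd if $k$ is even. So it is never $2$.
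\end{example}

Proposition~\ref{prop:haupt} also gives a criterion for the outer equivalence studied in \cite{MSS}, valid in any number of variables. It says that a semialgebraic homeomorphism only needs to preserve contact orders up to a fixed bound.

\begin{corollary}
Let $f$ and $g$ be mixed polynomials with weakly isolated singularities, and let $N$ be large. Suppose that there is a semialgebraic homeomorphism $h:(V(f),0)\to(V(g),0)$ with
\[
|h(x)-h(y)|+|x|^N\approx|x-y|+|x|^N .
\]
Then $V(f)$ and $V(g)$ are outer bi-Lipschitz equivalent.
\end{corollary}

\begin{proof}
Taking $y=0$ gives $|h(x)|\approx|x|$. So $h$ satisfies the hypotheses of Proposition~\ref{prop:haupt} for the triangulations of Lemma~\ref{lem:whitney}. We get an inner bi-Lipschitz homeomorphism $h'$ with $|h'(x)-h(x)|\lesssim|x|^N$. For pairs with $|x-y|\ge C|x|^N$, where $C$ is large, the hypothesis gives $|h'(x)-h'(y)|\approx|x-y|$. For closer pairs, the inner and outer distances are comparable on both sets.
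\end{proof}

\begin{remark}
Our results have three limitations. The inner bi-Lipschitz homeomorphisms that we construct are not claimed to be semialgebraic. The construction increases the embedding dimension, so it does not decide which geometries are realised in codimension two, and it does not address the ambient classification problem of \cite{MSS}. Finally, both Lemma~\ref{lem:whitney} and Lemma~\ref{lem:horn} use that the singularity is isolated. We do not know whether every compact semialgebraic set that is semialgebraically homeomorphic to a real algebraic set is inner bi-Lipschitz equivalent to one.
\end{remark}

\end{document}
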